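\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title[On log canonical rings near K\"ahler fibers]
{On the log canonical ring near a K\"ahler fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\db}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the relative log canonical ring of a log canonical pair, proper over a complex analytic space, is finitely generated near every point whose fiber is K\"ahler. The Kodaira dimension is arbitrary and the morphism need not be K\"ahler. The statement fails for fibers in Fujiki's class $\mathcal C$.
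\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Our goal is the following theorem.

\begin{thm}[Main Theorem]\label{main-thm}
Let $\pi\colon X\to S$ be a proper morphism of complex analytic spaces, and let $\Delta$ be an effective $\Q$-divisor with $(X,\Delta)$ log canonical. Let $s\in S$ be a point whose reduced fiber $X_s$ is a K\"ahler space. Then
$$
R(X/S,\Delta)=\bigoplus_{m\geq 0}\pi_*\OO_X(\lfloor m(K_X+\Delta)\rfloor)
$$
is a finitely generated $\OO_S$-algebra over a neighborhood of $s$.
\end{thm}

We do not assume that $\pi$ is flat, and we assume nothing about the other fibers. The hypothesis cannot be weakened to ``$X_s$ is in Fujiki's class $\mathcal C$''. In Example \ref{counter} the ring is not finitely generated, although $(X,\Delta)$ is log smooth and every irreducible component of every fiber is a K\"ahler manifold.

For a projective pair with Kodaira dimension two over a point, Theorem \ref{main-thm} is the main theorem of Liu \cite{liu}, which extends the plt case \cite{fujino-liu}. Much more is known now. The preprints \cite{oai-a,oai-m} give good minimal models for all projective log canonical pairs. By Enokizono--Hashizume \cite{eh}, this settles the case of a projective morphism $\pi$. The case of a compact K\"ahler pair over a point, conjectured in \cite{fujino-remarks}, follows from \cite{oai-k}. For non-projective morphisms over a base of positive dimension, the closest result is due to Das--Hacon--P\u aun \cite{dhp}, who assume that $(X,\Delta)$ is klt and that the total space $X$ is K\"ahler. Theorem \ref{main-thm} removes both assumptions. The second one is a real restriction: it fails for the Kuranishi family of a K3 surface.

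As in \cite{fujino-mori,fujino-liu,liu}, we transfer the ring to the base of the Iitaka fibration. The main point is that the moduli part is semi-ample near the fiber over $s$ (Theorem \ref{free-thm}). Bakker--Filipazzi--Mauri--Tsimerman \cite{bfmt} proved semi-ampleness for projective fibrations. Our variations of Hodge structures, however, need not have even a real polarization. We replace it by a symplectic form which tames the complex structure near $X_s$. Following Fujino--Gongyo \cite{fujino-gongyo}, we pass to a minimal log canonical center. We then split the Hodge line bundle by the Beauville--Bogomolov decomposition. The projective factor is handled by \cite{bfmt}. For the torus and symplectic factors we use Baily--Borel compactifications, as Fujino \cite{fujino-abelian} and Kim did in the polarized case (see the introduction of \cite{bfmt}). This is possible because the taming form gives period maps to larger Hermitian symmetric domains: $\mathrm{Sp}(2g,\R)$ is replaced by $\mathrm{SU}(g,g)$, and $\mathrm O(2,k)$ by $\mathrm O(2,k+1)$.

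The proof depends on the recent preprints quoted in Theorems \ref{mmp-thm} and \ref{hodge-thm}. We use their results as stated there. In particular, we do not give an independent proof of the case where $S$ is a point.

A reduced complex space is {\em K\"ahler} if it is covered by open sets with smooth strictly plurisubharmonic functions whose differences are locally real parts of holomorphic functions. A compact space is in class $\mathcal C$ if each of its components is bimeromorphic to a K\"ahler manifold. For compact spaces, both properties pass from the target to the source of a projective (for instance, finite) morphism. A {\em Zariski open} set is the complement of a nowhere dense closed analytic subset. We work over relatively compact open subsets of the base, so that resolutions can be taken projective. We write $\D$ for a small disc with coordinate $t$, and $B=B^+-B^-$ for the decomposition of a divisor into its positive and negative parts.

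\section{Preliminaries}\label{sec2}

\subsection{Minimal models}
We write $N(\cdot)$ for the negative part of the divisorial Zariski decomposition \cite{boucksom}. The following known results are used.

\begin{thm}\label{mmp-thm}
\begin{enumerate}
\item Let $Y\to S$ be a projective morphism of complex spaces and $(Y,\Delta_Y)$ a log canonical $\Q$-pair with $K_Y+\Delta_Y$ pseudo-effective over $S$. Then $(Y,\Delta_Y)$ has a good minimal model locally over $S$. Hence $R(Y/S,\Delta_Y)$ is locally finitely generated.
\item Let $F$ be a compact K\"ahler manifold and $\Gamma$ a simple normal crossing $\Q$-boundary. If $K_F+\Gamma\sim_\Q E\geq 0$ and $\kappa(F,E)=0$, then $E=N(E)$.
\item Let $F$ be a compact K\"ahler manifold, $(F,\Gamma)$ a klt pair, and $\beta$ a K\"ahler class with $K_F+\Gamma+\beta$ big. Then $K_F+\Gamma+\beta$ has a minimal model. Thus there is a bimeromorphic contraction to a normal compact K\"ahler space which contracts exactly the components of $N(K_F+\Gamma+\beta)$.
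\item A compact K\"ahler klt pair with $\Q$-linearly trivial log canonical divisor has a finite quasi-\'etale cover
$$
A\times (Z_0,\Delta_0)\times Z_1\times\dots\times Z_r .
$$
Here $A$ is a torus, $Z_1,\dots,Z_r$ are irreducible holomorphic symplectic varieties, and $(Z_0,\Delta_0)$ is a projective klt pair with $K_{Z_0}+\Delta_0\sim_\Q0$ whose resolutions have $h^{1,0}=h^{2,0}=0$.
\end{enumerate}
\end{thm}

Part (1) combines \cite{oai-a,oai-m} with \cite[Theorem 1.7]{hh} and \cite[Theorem 1.7]{eh}. Part (2) is the case $\kappa=0$ of \cite[Theorem 2.13]{oai-k}. The logarithmic Iitaka subadditivity assumed there follows from (1) by \cite[Theorem 1.2]{hashizume}. Part (3) is proved in \cite{hx}. Part (4) is \cite[Corollary 1.4]{mwwz}, where $Z_0$ collects the rationally connected factor and the strict Calabi--Yau factors of dimension at least three. It is projective by \cite{namikawa}.

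Let $u\ne0$ be a meromorphic $m$-canonical form on a connected compact manifold $F$, with $m$ even. Put $B=-\frac1m\dv(u)$. We call $(F,u)$ {\em rigid} if $B$ has simple normal crossing support and coefficients at most one, and $\kappa(F,B^-)=0$. A {\em stratum} $W$ is $F$ itself or a component of an intersection of components of $B^{=1}$. We denote the residue of $u$ on $W$ by $u_W$.

\begin{lem}\label{rigid-lem}
Let $(F,u)$ be rigid with $F$ K\"ahler.
\begin{enumerate}
\item The pair $(W,u_W)$ is rigid for every stratum $W$.
\item If $B^{=1}=0$, then some finite cover of $F$, \'etale outside $\Supp B$, is bimeromorphic to a product as in Theorem \ref{mmp-thm}\,(4). On this product, $u$ is a product of nowhere vanishing log $m$-canonical forms on the factors.
\end{enumerate}
\end{lem}

\begin{proof}
We have $K_F+B^+\sim_\Q B^-=N(B^-)$ by Theorem \ref{mmp-thm}\,(2). Choose a K\"ahler class $\beta$ such that $B^{=1}+\beta$ is K\"ahler. For small rational $\delta>0$, the negative part of
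$$
B^-+\delta\beta\equiv K_F+(B^+-\delta B^{=1})+\delta(B^{=1}+\beta)
$$
has the same support as $B^-$. Theorem \ref{mmp-thm}\,(3) gives $F\dashrightarrow F'$ contracting exactly the components of $B^-$. Then $B':=-\frac1m\dv_{F'}(u)$ is effective, and $(F',B')$ is crepant to $(F,B)$.

For (1), by induction we may assume that $W$ is a divisor. Put $B_W=(B-W)|_W$. Let $W'$ be the normalization of the strict transform of $W$. The different on $W'$ is effective, so prime divisors on $W'$ have log discrepancy at most one for $(W,B_W)$. On the other hand, $(W,\Supp B_W)$ is log canonical, so every divisor centered in $\Supp B_W^-$ has log discrepancy greater than one. Hence a meromorphic function on $W$ with poles only along $B_W^-$ has no poles on $W'$. It is therefore constant.

For (2), apply Theorem \ref{mmp-thm}\,(4) to $(F',B')$. Outside a subset of codimension two, $F\setminus\Supp B$ embeds in the smooth locus of $F'$. We conclude by purity of the branch locus.
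\end{proof}

\subsection{Hodge line bundles}
Let $Y$ be an irreducible complex space. Let $L$ be a line bundle with a continuous Hermitian metric on a smooth Zariski open set $Y^\circ$. An {\em arc} is a holomorphic map $\gamma\colon\D\to Y$ with $\gamma(\D^*)\subset Y^\circ$. We say that $L$ is {\em free} on $Y$ if, after shrinking $Y^\circ$, there are $k>0$ and finitely many $u_j\in H^0(Y^\circ,L^k)$ such that
\begin{equation}\label{free-eq}
\log\max_j\|u_j(\gamma(t))\|=o(\log|t|)\qquad(t\to0)
\end{equation}
for every arc $\gamma$. Freeness is preserved by tensor products and by pullback under maps with Zariski dense image. It is unchanged if the metric is multiplied by a function whose logarithm is $o(\log|t|)$ on arcs.

\begin{lem}\label{descent-lem}
Let $g\colon Y'\to Y$ be proper and surjective with $Y'$ irreducible. If $g^*L$ is free, then so is $L$.
\end{lem}

\begin{proof}
We may assume that $Y'$ is normal. Let $u_j$ be sections on $Y'^\circ$ satisfying \eqref{free-eq}. Applying \eqref{free-eq} to discs transversal to the boundary, we see that they extend to $g^{-1}(Y^\circ)$. So they come from the Stein factorization $Y''$, which has some degree $d$ over $Y$. Shrink $Y^\circ$ so that the part of $Y''$ above it is \'etale and lies in the image of $Y'^\circ$.

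Let $e_l(u_j)$, $1\le l\le d$, be the elementary symmetric functions of the $d$ values of $u_j$. Then $\max_{j,l}\|e_l(u_j)\|^{1/l}$ is comparable to the largest norm of these values. Since $g$ is proper, after a ramified base change each of the $d$ lifts of an arc to $Y''$ lifts to an arc in $Y'$. Hence the sections $e_l(u_j)^{d!/l}$ satisfy \eqref{free-eq}.
\end{proof}

Finite \'etale covers of $Y^\circ$ extend to finite covers of $Y$ by the Grauert--Remmert theorem, so the lemma applies to them. We need three further known results.

\begin{thm}\label{hodge-thm}
\begin{enumerate}
\item Let $\mathcal D$ be the domain of positive $g$-planes for a Hermitian form of signature $(g,g)$ over $\Q(i)$, or the domain of positive isotropic lines for a rational quadratic form of signature $(2,k)$ with $k\geq3$. Consider a holomorphic map from the universal cover of $Y^\circ$ to $\mathcal D$, equivariant for a representation in an arithmetic subgroup of $\mathrm{SU}(g,g)$, respectively $\mathrm O(2,k)$. Then the determinant of the tautological bundle, with its invariant metric, induces a free bundle on $Y$.
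\item Consider an algebraic family of projective klt pairs $(Z_\tau,\Delta_\tau)$, $\tau\in T$, with $K_{Z_\tau}+\Delta_\tau\sim_\Q0$. Let $\widetilde Z_\tau$ be a smooth projective family of equivariant resolutions of their index one covers. The tautological top forms span a line bundle $L_T$. With the $L^2$ metric, it is free on a compactification of $T$.
\item For a polarized variation of integral Hodge structures on a Zariski open subset of a complex manifold $M$, each irreducible component of the locus of Hodge classes extends to an analytic space finite over $M$.
\end{enumerate}
\end{thm}

In (1) we may take the group to be neat by Lemma \ref{descent-lem}. A power of the bundle is the canonical bundle. Its natural extension to the Baily--Borel compactification is ample \cite{bb}, and local generators have norms of logarithmic growth \cite[Section 3]{mumford}. Punctured discs extend by \cite{borel}, which gives \eqref{free-eq}. Part (2) is \cite[Theorem 1.5]{bfmt}: on a suitable alteration the moduli part is the Schmid extension of $L_T$, whose local generators have norms of logarithmic growth. Part (3) is the analytic form of the theorem of Cattani--Deligne--Kaplan; see \cite[Theorem 1.5]{cdk} and \cite{schnell}.

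Note that in (2) the tautological form spans its whole eigenspace in $H^0(\widetilde Z_\tau,K_{\widetilde Z_\tau})$. Indeed, any other form in this eigenspace differs from it by a rational function on $Z_\tau$, and this function has no poles because $\Delta_\tau\geq0$.

\subsection{Connectedness lemma}
The next lemma shows that log canonical thresholds can be read off from any minimal stratum. For projective fibrations, compare \cite{fujino-gongyo} and \cite[Subsection 2.2]{liu}.

\begin{lem}\label{conn-lem}
Let $f\colon X\to\D$ be a proper surjective morphism with connected fibers from a manifold, with $X_0$ in class $\mathcal C$. Let $u$ be a meromorphic relative $m$-canonical form, and put $B=-\frac1m\dv(u\otimes(dt/t)^m)$. Assume that over $\D^*$ the map $f$ is smooth, $B$ is relatively simple normal crossing with coefficients at most one, and
\begin{equation}\label{rank-eq}
h^0(W_t,\lceil B^-\rceil|_{W_t})=1
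\end{equation}
for every stratum $W_t$ of $X_t$. Let $c$ be the largest number such that $(X,B+cX_0)$ is sub log canonical. Then for minimal strata $W_t$ we have
$$
\log\int_{W_t}|u_{W_t}|^{2/m}=2c\log|t|+o(\log|t|).
$$
\end{lem}

\begin{proof}
A base change of degree $k$ multiplies $c$ by $k$, and a modification centered in $X_0$ does not change $c$. So we may assume that $f$ is semistable, $X_0\cup\Supp B$ is simple normal crossing, and the horizontal strata have connected fibers. Multiplying $u$ by a power of $t$, we may assume that $c=0$. Then the vertical part $V$ of $B^{=1}$ is nonzero.

We claim that every horizontal component $H$ of $B^{=1}$ meets $V$. Granting this, $(H,u_H)$ satisfies the same assumptions with $c=0$. By induction we reach a minimal stratum. There the integral is comparable to a power of $|\log|t||$, by a computation in local coordinates.

Suppose that $H\cap V=\emptyset$. Extract an $m$-th root and apply semistable reduction again. We get a projective generically finite map $\rho\colon X'\to X$, a semistable map $f'\colon X'\to\D$, and a meromorphic top form $\Theta$ with $\Theta^m=\rho^*(u\otimes(dt/t)^m)$. We arrange that $X'_0\cup\Supp\dv\Theta$ is simple normal crossing. The poles of $\Theta$ are simple. Write its polar divisor as $V'+H'+H''$, where $V'$ is the vertical part and $H''$ consists of the horizontal components mapping into $H$. The components of $V'$ map onto vertical strata of $B^{=1}$, hence into $V$. Thus $V'\cap H''=\emptyset$.

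Let $\iota$ be the inclusion of the complement of $H'$. The strata of $X'_0$ are in class $\mathcal C$, so mixed Hodge theory shows that
$$
H^q(X'_0,\iota_!\C)\to H^q(X'_0,\OO_{X'_0}(-H'))
$$
is surjective. This map factors through the stalk of $R^qf'_*\OO_{X'}(-H')$. By cohomology and base change, all these sheaves are free at $0$; this is the argument of Du Bois and Jarraud. By duality, $R^1f'_*\omega_{X'}(H')$ is free at $0$. Therefore the polar part of $\Theta$ along $V'$ lifts to a section $\Theta_1$ of $\omega_{X'}(H'+V')$.

The function $\Theta_1/\Theta$ equals one generically on $V'$ and vanishes on $H''$. So $\varphi=\Tr_\rho(\Theta_1/\Theta)$ equals $\deg\rho$ generically on $V$ and vanishes on $H$. It has no pole along $B^{=1}$. Let $E$ be a horizontal prime divisor with coefficient $b<1$ in $B$. Along a divisor dominating $E$ with ramification index $e$, the form $\Theta_1$ is holomorphic and $\Theta$ has order $e(1-b)-1$. Hence $\ord_E\varphi>b-1$, that is, $\ord_E\varphi\geq\lfloor b\rfloor$. By \eqref{rank-eq}, $\varphi$ is constant on general fibers. Since it vanishes on $H$, it is zero. This is a contradiction.
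\end{proof}

\section{On K\"ahler fibers}\label{sec3}

We call a closed real $2$-form $\Omega$ on a complex manifold {\em tame} if $\omega:=\Omega^{1,1}$ is positive. We call it {\em $\varepsilon$-tame} if moreover $|\Omega^{2,0}(v,w)|\leq\varepsilon|v|_\omega|w|_\omega$. For a tame form we have $\partial\db\omega=0$. Also $(\Omega^p)^{p,p}\geq\omega^p$, since the other terms are positive multiples of $(\Omega^{2,0})^k(\Omega^{0,2})^k\omega^{p-2k}$. The first lemma is close to Bingener's construction of weakly K\"ahler structures \cite{bingener}.

\begin{lem}\label{tame-lem}
Let $K$ be a compact analytic subset of a manifold $X$ which is a K\"ahler space. Then near $K$ there is a tame form $\Omega$ such that the coefficients of $\Omega^{0,2}$ lie in $\mathcal I_K\cdot C^\infty_X$. For every $\varepsilon>0$, some neighborhood of $K$ carries an $\varepsilon$-tame form with rational cohomology class.
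\end{lem}

\begin{proof}
Extend the K\"ahler data to a sufficiently fine finite open cover of $K$ in $X$. We get smooth functions $\varphi_j$, with Levi form positive on the Zariski tangent spaces $T_pK$, and holomorphic functions $g_{jk}=-g_{kj}$, such that $e_{jk}:=\varphi_j-\varphi_k-\re g_{jk}$ vanishes on $K$. The holomorphic part of the Taylor series of $e_{jk}$ at $p\in K$ vanishes on all holomorphic discs in $K$ through $p$. So it lies in the completed ideal of $K$, and $\partial e_{jk}$ vanishes on $T_pK$.

Let $\rho_k$ be a partition of unity, and put
$$
\psi_j=\sum_k\rho_k(\varphi_k+\re g_{jk})=\varphi_j-\sum_k\rho_ke_{jk}.
$$
On $T_pK$ we have $i\partial\db\psi_j=\sum\rho_k\,i\partial\db\varphi_k>0$. After shrinking the cover, write $g_{jk}+g_{kl}+g_{lj}=a_{jkl}+b_{jkl}$, where $a$ is a locally constant imaginary cocycle and $b$ is a cocycle in $\mathcal I_K$. Put
$$
G_{jk}=g_{jk}-\sum_l\rho_lb_{jkl},\qquad \zeta_j=\sum_k\rho_k\,\db G_{jk}.
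$$
Then $\re G_{jk}=\psi_j-\psi_k$, and the coboundary of $G$ is $a$. Thus $\zeta_j-\zeta_k=\db G_{jk}$, and $\zeta_j$ has coefficients in $\mathcal I_K\cdot C_X^\infty$. The real $1$-forms with $(0,1)$-part $i\db\psi_j-i\zeta_j$ differ by $d\im G_{jk}$. So their differentials glue to a closed form
$$
\Omega_0=2i\partial\db\psi_j-i\,d\zeta_j+i\,d\bar\zeta_j.
$$
Its $(0,2)$-part is as required, and its $(1,1)$-part is positive on each $T_pK$.

Let $\chi=\sum\rho_j|f_{jl}|^2$, where the $f_{jl}$ generate $\mathcal I_K$ on the $j$-th open set. At $p\in K$ the Levi form of $\chi$ is semipositive with kernel $T_pK$. By compactness, $\Omega=\Omega_0+Ci\partial\db\chi$ is tame near $K$ for large $C$. It is $\varepsilon/2$-tame on a smaller neighborhood. Since $H^2(K,\Q)$ is the direct limit of the cohomology of the neighborhoods of $K$, adding a small closed form makes the class rational.
\end{proof}

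The estimate in the next proof is the one of Chiose \cite{chiose-rank} and Popovici \cite{popovici}.

\begin{lem}\label{closed-lem}
Let $X\to Y$ be a proper submersion with connected fibers over a connected manifold. If $X$ has a tame form $\Omega$ and one fiber is K\"ahler, then all fibers are K\"ahler.
\end{lem}

\begin{proof}
The K\"ahler locus is open by the theorem of Kodaira and Spencer. We show that it is closed. On a K\"ahler fiber $F$ of dimension $n$, write $[\Omega]=\alpha+[\sigma+\bar\sigma]$ with $\alpha\in H^{1,1}$ and $\sigma$ holomorphic. The class $\alpha$ contains the tame form $\Omega-\sigma-\bar\sigma$. So $\alpha$, and its sum with any K\"ahler class, has positive volume on every subvariety. By \cite{dp}, $\alpha$ is K\"ahler.

Let $g$ be a Gauduchon metric on $F$. By Yau's theorem there is a K\"ahler form $\beta\in\alpha$ such that $\beta^n$ is a constant multiple of $\omega\wedge g^{n-1}$. The inequality $\operatorname{tr}_g\beta\cdot\operatorname{tr}_\beta\omega\geq\operatorname{tr}_g\omega$ and the Cauchy--Schwarz inequality give
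$$
\int\beta\wedge g^{n-1}\int\beta^{n-1}\wedge\omega\ \geq\ \frac1n\int\beta^n\int\omega\wedge g^{n-1}.
$$
Here $\int\beta^{n-1}\wedge\omega=\int\beta^{n-1}\wedge\Omega=\int\beta^n$. So $\alpha-\omega/n$ pairs non-negatively with every $g^{n-1}$. By Lamari's duality \cite{lamari}, $\alpha$ contains a closed current $T\geq\omega/n$. Its mass satisfies
$$
\int T\wedge\omega^{n-1}\leq\alpha\cdot[\Omega]^{n-1}\leq[\Omega]^n,
$$
where the last inequality follows by expanding both sides in $\alpha$, $\sigma$ and $\bar\sigma$. This bound does not depend on $F$. Taking a weak limit, we get a K\"ahler current on any limit of K\"ahler fibers. Such a limit fiber is in class $\mathcal C$ by \cite{dp}. It has a $\partial\db$-closed Hermitian form, so it is K\"ahler by \cite{chiose}.
\end{proof}

Bingener \cite{bingener} proved stability of the K\"ahler property when $H^2(X_0,\R)\to H^2(X_0,\OO)$ is surjective. This can fail for normal crossing fibers, so we need the following.

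\begin{lem}\label{smoothing-lem}
Let $f\colon X\to\D$ be proper and semistable with $X_0$ K\"ahler. Then $X_t$ is K\"ahler for small real $t>0$.
\end{lem}

\begin{proof}
Cover $X_0$ by finitely many relatively compact charts $(x_1,\dots,x_k,y)$ with $t=x_1\cdots x_k$. We use the logarithmic coordinates $(\log x_j,y)$. Call a family of forms on $X_t$, $t>0$, {\em moderate} if each derivative of its coefficients in these coordinates is bounded by a power of $|\log t|$.

A moderate family of exact forms has a moderate family of primitives. To see this, put $w_j=\log|x_j|$ and patch the local fields $\sum w_j\,\partial/\partial w_j$ by a partition of unity on $X$. The result lifts $w\,\partial/\partial w$, where $w=\log|t|$. It is bounded on $X$. Two local fields differ by a field with bounded logarithmic derivatives of all orders, because $x_j\log|x_j|$ has this property. So the patched field has bounded logarithmic derivatives of all positive orders. Its flow for time $\tau$ therefore has logarithmic derivatives $O(e^{C|\tau|})$. It carries a fixed fiber $X_{t_0}$ to $X_t$ in time $\log(\log t/\log t_0)$. It remains to solve for the primitives on $X_{t_0}$.

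We now use the limit mixed Hodge structure \cite[Chapter 11]{ps}. The sheaf $\mathcal H=R^2f_*\Omega^\bullet_{X/\D}(\log X_0)$ is the canonical extension. Its Hodge filtration has locally free graded pieces $R^qf_*\Omega^p_{X/\D}(\log X_0)$. The weight filtration is that of the monodromy logarithm $N$. These facts need only a class on $X_0$ which is K\"ahler on each component. Consequently $e^{iyN}F_{\lim}$ is a pure Hodge structure of weight two for $y\gg0$ (cf. \cite[Section 3]{cks}).

Take a frame of $F^1\mathcal H$ and the conjugate of a frame of $F^2\mathcal H$. In a flat basis, their determinant on $X_t$ is a nonzero polynomial in $\log t$ plus $O(t^{1/2})$. So they form a basis of $H^2(X_t,\C)$, in which sections of $\mathcal H$ have coordinates bounded by powers of $|\log t|$. By the Dolbeault resolution, sections of $\mathcal H$ are represented by moderate closed forms. For sections of $F^1$ these have no $(0,2)$-part, and for sections of $F^2$ they are holomorphic.

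Lemma \ref{tame-lem} gives a tame form $\Omega$ with $\Omega^{0,2}=t\eta$, where $\eta$ is smooth and $\db$-closed on $X$. Since $\mathcal H\to R^2f_*\OO_X$ is surjective, $\eta|_{X_t}=\xi_t^{0,2}$ for a moderate closed family $\xi_t$ coming from $\mathcal H$. By the above,
$$
\xi_t=\xi'_t+\bar\sigma_t+d\gamma_t
$$
with moderate terms, where $(\xi'_t)^{0,2}=0$ and $\sigma_t$ is a closed holomorphic $2$-form. The real closed form $\theta_t=2t\re(\bar\sigma_t+d\gamma_t^{0,1})$ has $(0,2)$-part $t\eta$. It is $O(t^{3/4})$ in logarithmic coordinates.

Finally let $\psi=\sum_E\|s_E\|^{1/2}$, where $E$ runs over the components of $X_0$ and $s_E$ is the canonical section of $\OO_X(E)$ with a smooth metric. Since $\|s_E\|\geq c\,t$, for small $\delta>0$ the form $\omega+\delta i\partial\db\psi$ is bounded below on $X_t$ by $c't^{1/2}$ times the Euclidean metric of the logarithmic coordinates. Hence $\Omega+\delta i\partial\db\psi-\theta_t$ is a K\"ahler form on $X_t$ for small $t$.
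\end{proof}

\begin{cor}\label{near-cor}
Let $f\colon X\to Y$ be proper, and let $K\subset Y$ be a compact analytic subset with $f^{-1}(K)$ K\"ahler. Over a suitable neighborhood of $K$ the following hold.
\begin{enumerate}
\item If $X$ and $Y$ are manifolds and $f$ is surjective with connected fibers, then the fibers over regular values are K\"ahler.
\item Every fiber is in class $\mathcal C$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), we may assume that $Y$ is connected and meets $K$, and that $X$ has a tame form. Take an arc of regular values centered in $K$. The central fiber of a semistable reduction along it is projective over $f^{-1}(K)$, hence K\"ahler. Now apply Lemmas \ref{smoothing-lem} and \ref{closed-lem}.

For (2), use induction on $\dim X$. We may assume that $X$ is irreducible and $f$ is surjective. After resolution and Stein factorization, (1) shows that the fibers over a Zariski open set are images of K\"ahler manifolds. The other fibers lie in a proper analytic subset of $X$, to which the induction applies.
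\end{proof}

The following is our substitute for the Hodge--Riemann relations.

\begin{lem}\label{hr-lem}
For each $n$ there is $\varepsilon_n>0$ with the following property. Let $\Omega$ be an $\varepsilon_n$-tame form on a connected compact K\"ahler manifold $F$ of dimension $n$.
\begin{enumerate}
\item The form $h(x,y)=i\int x\wedge\bar y\wedge\Omega^{n-1}$ on $H^1(F,\C)$ is positive definite on $H^{1,0}$. We have $|h(x,\bar y)|^2\leq h(x,x)h(y,y)$ for $x,y\in H^{1,0}$.
\item For $n\geq2$, the form
$$
Q(x,y)=\int xy\,\Omega^{n-2}\int\Omega^n-2\int x\,\Omega^{n-1}\int y\,\Omega^{n-1}
$$
is positive definite on $H^+=(H^{2,0}\oplus H^{0,2})_\R$ and negative definite on $H^-=H^{1,1}_\R$. For $\sigma\in H^{2,0}$, $x\in H^+$ and $y\in H^-$ we have
$$
2|Q(\sigma,\sigma)|\leq Q(\sigma,\bar\sigma),\qquad 4Q(x,y)^2\leq|Q(x,x)Q(y,y)|.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega$ be $\varepsilon$-tame, scaled so that $\int\Omega^n=1$. We take $L^2$ norms with respect to $\omega$. Replacing $\Omega$ by $\omega$ changes each integrand by $O(\varepsilon)$ times the product of the pointwise norms, with constants depending only on $n$. This proves (1). It also gives
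$$
Q(\sigma,\bar\sigma)=(c_n+O(\varepsilon))\|\sigma\|^2,\quad Q(\sigma,\sigma)=O(\varepsilon)\|\sigma\|^2,\quad Q(\sigma,y)=O(\varepsilon)\|\sigma\|\|y\|
$$
for every closed $(1,1)$-form $y$, where $c_n>0$.

The operator $\varphi\mapsto i\partial\db\varphi\wedge\Omega^{n-1}/\Omega^n$ is elliptic of index zero, and its kernel consists of the constants. By Stokes' theorem its image is the space of functions of mean zero. So each class in $H^-$ contains a $(1,1)$-form $y$ with $y\,\Omega^{n-1}/\Omega^n$ constant. For this form,
$$
Q(y,y)=\int\Big(\frac{y^2\Omega^{n-2}}{\Omega^n}-2\Big(\frac{y\,\Omega^{n-1}}{\Omega^n}\Big)^2\Big)\Omega^n.
$$
The integrand is negative definite in $y$ when $\Omega=\omega$, by the primitive decomposition. Hence $Q(y,y)\leq-c'_n\|y\|^2$ for small $\varepsilon$, and (2) follows.
\end{proof}

\begin{lem}\label{linear-lem}
Let $q$ and $Q$ be symmetric bilinear forms on a finite-dimensional real vector space $R$. There is $C>0$ with the following property. Let $R=R^+\oplus R^-$ be any $q$-orthogonal decomposition such that $q$ and $Q$ are positive definite on $R^+$, $Q$ is negative definite on $R^-$, and $4Q(x,y)^2\leq|Q(x,x)Q(y,y)|$ on $R^+\times R^-$. Then $C^{-1}Q\leq q\leq CQ$ on $R^+$.
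\end{lem}

\begin{proof}
In a suitable basis adapted to the decomposition, $q=\operatorname{diag}(d_j)$ and $Q=J+E$, where $J=\operatorname{diag}(\pm1)$ and $\|E\|\leq1/2$. For $0\leq\tau\leq1$, each root $\lambda$ of $\det(q-\lambda(J+\tau E))$ satisfies $|\lambda\mp d_j|\leq|\lambda|/2$ for some $j$. So $|\lambda|$ lies in one of the intervals $[2|d_j|/3,2|d_j|]$. The roots move continuously with $\tau$, starting from the $\pm d_j$. Hence every nonzero $|d_j|$ is within a factor $3^{\dim R}$ of the absolute value of a nonzero root of $\det(q-\lambda Q)$. These roots do not depend on the basis.
\end{proof}

\section{On lc-trivial fibrations}\label{sec4}

Let $f\colon X\to Y$ be a proper surjective morphism with connected fibers between connected manifolds. Let $u$ be a meromorphic relative $m$-canonical form whose divisor has simple normal crossing support. Assume that $(X_y,u|_{X_y})$ is rigid for very general $y$. Choose a Zariski open set $Y^\circ$ over which $f$ is smooth and $\dv(u)$ is relatively simple normal crossing. Fix a minimal horizontal stratum $W$. Let $L$ be the line bundle on $Y^\circ$ generated by $u$, with the metric
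$$
\|u\|(y)=\Big(\int_{W_y}|u_{W_y}|^{2/m}\Big)^{m/2}.
$$
The next theorem is the b-semi-ampleness of the moduli part, in metric form.

\begin{thm}\label{free-thm}
Let $K\subset Y$ be a connected compact analytic subset with $f^{-1}(K)$ K\"ahler. Then $L$ is free on a neighborhood of $K$.
\end{thm}

\begin{proof}
Fix $\varepsilon$ with $2\varepsilon\leq\varepsilon_n$ for all $n\leq\dim X$. Shrink $Y$ so that Corollary \ref{near-cor} holds and $X$ has an $\varepsilon$-tame form with rational class. From now on we shrink $Y$ only to relatively compact connected open subsets, which may be taken as large as we wish.

Every family constructed below is projective over a base change of $f$. So its general fibers are K\"ahler. It also carries a closed form $\Omega$ with rational class which is $2\varepsilon$-tame on the smooth fibers: add to the pulled back form a small rational multiple of the Chern form of a relatively ample line bundle. By Lemma \ref{descent-lem}, we are free to make proper surjective base changes.

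\smallskip
\noindent{\em Step 1: reduction to the klt case.}
By Lemma \ref{rigid-lem}\,(1) and semicontinuity, we may shrink $Y^\circ$ so that \eqref{rank-eq} holds on all its fibers. By Lemma \ref{conn-lem}, the integrals over the components of $W_y$ have the same logarithm up to $o(\log|t|)$ on every arc. So we may replace $f$ by the Stein factorization of $W\to Y$, and $u$ by $u_W$. After resolving, we may thus assume that $W=X$.

\smallskip
\noindent{\em Step 2: covers.}
The map $U=f^{-1}(Y^\circ)\setminus\Supp\dv(u)\to Y^\circ$ is a topological fiber bundle. After base change by $f$ itself, with $U$ as the new $Y^\circ$, it has a section. Then $\pi_1(U)=\pi_1(U_y)\rtimes\pi_1(Y^\circ)$. The group $\pi_1(U_y)$ is finitely generated, so it has finitely many subgroups of each finite index. By Baire's theorem, one subgroup $H$ defines a cover as in Lemma \ref{rigid-lem}\,(2) for all $y$ in a non-meager subset $\Sigma$ of a small ball. The stabilizer of $H$ has finite index in $\pi_1(Y^\circ)$. So after a finite base change, $H$ comes from a finite \'etale cover of $U$.

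On this cover extract an $m$-th root $\nu$ of $u$, choose a component, and pass to the Stein factorization. Then compactify over $Y$ and resolve equivariantly. We again write $f\colon X\to Y$ for the resulting family, and $n$ for its fiber dimension. A finite cyclic group $G$ acts on the fibers. The form $\nu$ is a holomorphic $n$-form on each fiber over $Y^\circ$, on which $G$ acts by a character $\chi$. For $y$ in a non-meager set, still called $\Sigma$, the fiber $X_y$ is equivariantly bimeromorphic to
$$
A\times\widetilde Z_0\times Z_1\times\dots\times Z_r.
$$
Here $\widetilde Z_0$ is a projective resolution of the index one cover of $(Z_0,\Delta_0)$, and $G$ acts only on this factor. We must show that the bundle $L'$ generated by $\nu$, with the $L^2$ metric, is free.

\smallskip
\noindent{\em Step 3: splitting the Hodge line.}
Remove a meager set from $\Sigma$, so that every rational Hodge substructure and Hodge tensor at a point of $\Sigma$ remains one over the whole universal cover of $Y^\circ$. Fix $b\in\Sigma$. Put $g=\dim A$, $p=\dim Z_0$, and $2n_j=\dim Z_j$ for $j\geq1$. On $X_b$ we have
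$$
\nu=\eta\wedge\rho,\qquad \rho=\alpha\wedge\sigma_1^{n_1}\wedge\dots\wedge\sigma_r^{n_r},
$$
where $\eta$ and $\alpha$ are top forms on $\widetilde Z_0$ and $A$, and $\sigma_j$ is the symplectic form of $Z_j$.

Let $V=H^1(X_b,\Q)^G=H^1(A,\Q)$. Let $R_0\subset H^p(X_b,\Q)$ and $R_j\subset H^2(X_b,\Q)$ be the smallest rational Hodge substructures containing $\eta$ and $\sigma_j$. Hodge structures generated by holomorphic forms, and their cup products, are bimeromorphic invariants, as one sees on a common resolution. So we can compute on the product. The Beauville--Bogomolov form of $Z_j$ gives a rational form $q_j$ on $R_j$, compatible with the Hodge structure, with $q_j(\sigma_j,\bar\sigma_j)>0$. By the Fujiki relation \cite[Section 5]{bl},
\begin{equation}\label{fujiki-eq}
x\wedge\prod_{j\geq1}x_j^{2n_j}=\det(x)\prod_{j\geq1}q_j(x_j,x_j)^{n_j}\cdot v
\qquad(x\in\Lambda^{2g}V,\ x_j\in R_j).
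\end{equation}
Here $v$ is a nonzero rational multiple of the point class of $A\times\prod_{j\geq1}Z_j$. The pairing $\int v\wedge x\wedge x'$ on $R_0$ is a multiple of the intersection form of $\widetilde Z_0$. Up to sign it is a polarization, since $R_0$ lies in the primitive cohomology.

All these data extend flatly over the universal cover. We get line bundles
$$
L_A=\Lambda^gV^{1,0},\qquad L_j=R_j^{2,0}\ \ (j\geq1),\qquad (R_0^{p,0})_\chi,
$$
whose local generators we still call $\alpha$, $\sigma_j$ and $\eta$. The image of a flat morphism of Hodge structures has constant Hodge numbers, also on $G$-eigenspaces. Hence at every point $\sigma_j^{n_j+1}=0$, the form $\eta\wedge\rho$ generates $L'=H^{n,0}_\chi$, and
$$
(H^{2,0})^G=\Lambda^2V^{1,0}\oplus L_1\oplus\dots\oplus L_r.
$$

We next check that the monodromy permutes $L_1,\dots,L_r$. We have
$$
\alpha\wedge\Big(\sum c_j\sigma_j\Big)^{\sum n_j}=\text{const}\cdot\prod c_j^{n_j}\cdot\rho.
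$$
So the cup product determines the lines $L_j$ modulo $\Lambda^2V^{1,0}$, together with the numbers $n_j$. If $0\neq\tau\in\Lambda^2V^{1,0}$, choose $\tau'\in\Lambda^{g-2}V^{1,0}$ with $\tau\wedge\tau'=\alpha$. Then
$$
(\sigma_j+\tau)^{n_j+1}\wedge\tau'=(n_j+1)\sigma_j^{n_j}\wedge\alpha\neq0.
$$
So the cup product determines the set of lines $\{L_j\}$ itself. After a finite base change, each $L_j$ is invariant, and so is the subvariation $R_j$ it generates.

By \eqref{fujiki-eq}, the class $\rho\wedge\bar\rho$ is a nonzero multiple of $v$. Its ray is invariant and $v$ is rational, so $v$ is invariant. The variation $V_0=v\wedge R_0$ is the smallest one containing $\nu\wedge\bar\rho$, so it is invariant too. It is polarized, up to sign, by the invariant form $(v\wedge x,v\wedge x')\mapsto\int v\wedge x\wedge x'$. Let $L_0\subset V_0\otimes\OO$ be generated by $v\wedge\eta$. The rule $(v\wedge\eta)\otimes\rho\mapsto\eta\wedge\rho$ commutes with the monodromy, because $v\wedge\eta$ is recovered from $(\eta\wedge\rho)\wedge\bar\rho$ by dividing by the ratio of $\rho\wedge\bar\rho$ to $v$. Thus on $Y^\circ$
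$$
L'\simeq L_0\otimes L_A\otimes\bigotimes_{j\geq1}L_j^{n_j}.
$$
On the universal cover, \eqref{fujiki-eq} gives
\begin{equation}\label{norm-eq}
\|\eta\wedge\rho\|^2=\text{const}\cdot\Big|\int v\wedge\eta\wedge\bar\eta\Big|\cdot|\det(\alpha\wedge\bar\alpha)|\cdot\prod_{j\geq1}q_j(\sigma_j,\bar\sigma_j)^{n_j}.
\end{equation}
It suffices to show that each factor is free for a metric uniformly comparable to the one appearing in \eqref{norm-eq}.

\smallskip
\noindent{\em Step 4: the torus factor.}
The form $h$ of Lemma \ref{hr-lem} is flat and defined over $\Q(i)$. It is positive on $V^{1,0}$ and negative on $V^{0,1}$. So $V^{1,0}$ defines a holomorphic map to the domain of $\mathrm{SU}(g,g)$. The monodromy is integral and symplectic. By Theorem \ref{hodge-thm}\,(1), $L_A$ is free for the metric $\det h$.

Take an $h$-orthonormal basis of $V^{1,0}$ together with its conjugate. The Gram matrix is $\left(\begin{smallmatrix}1&E\\E^*&-1\end{smallmatrix}\right)$ with $\|E\|\leq1$, and its determinant has absolute value between $1$ and $2^g$. Hence $\det h$ is uniformly comparable to $|\det(\alpha\wedge\bar\alpha)|$.

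\smallskip
\noindent{\em Step 5: the symplectic factors.}
The form $Q$ of Lemma \ref{hr-lem} is flat and rational. It has signature $(2,\dim R_j-2)$ on $R_j$. By Lemma \ref{linear-lem}, $Q(\sigma_j,\bar\sigma_j)$ and $q_j(\sigma_j,\bar\sigma_j)$ are uniformly comparable.

The line $L_j$ need not be $Q$-isotropic. The restriction of $Q$ to $L_j$ is a section of $L_j^{-2}$, and it is meromorphic on $Y$. Indeed, by regularity of the Gauss--Manin connection, the Hodge filtration and all flat tensors are meromorphic on the Deligne extension, and $L_j$ was cut out algebraically from these data in Step 3. So after shrinking $Y^\circ$ and passing to a cover of degree at most two, there is a holomorphic section $\ell$ of $L_j^{-1}$ with $\ell(\sigma_j)^2=Q(\sigma_j,\sigma_j)$.

Give $R_j\oplus\Q^3$ the form $\widetilde Q=Q\oplus\langle-1,-1,-1\rangle$. The last two coordinates only ensure $k\geq3$ in Theorem \ref{hodge-thm}. The vector $\widetilde\sigma=(\sigma_j,\ell(\sigma_j),0,0)$ is isotropic, and
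$$
\widetilde Q(\widetilde\sigma,\overline{\widetilde\sigma})=Q(\sigma_j,\bar\sigma_j)-|Q(\sigma_j,\sigma_j)|
$$
lies between $\frac12Q(\sigma_j,\bar\sigma_j)$ and $Q(\sigma_j,\bar\sigma_j)$. So $L_j$ is free by Theorem \ref{hodge-thm}\,(1).

\smallskip
\noindent{\em Step 6: the projective factor.}
The variation $V_0$ was characterized without reference to $b$. So for every $y\in\Sigma$ there is a pair $(Z_0,\Delta_0)$ and a $G$-equivariant Hodge embedding
$$
V_{0,y}(n-p)\hookrightarrow H^p(\widetilde Z_0,\Q)
$$
preserving the pairings up to a constant. All such pairs, with their covers, occur in countably many families as in Theorem \ref{hodge-thm}\,(2), over smooth quasi-projective bases $T$. An integral multiple of the embedding is a Hodge class of a polarizable variation on $Y^\circ\times T$.

There are countably many irreducible components of loci of Hodge classes. So one component $C^\circ$ containing such an embedding has non-meager image in $Y^\circ$. By Theorem \ref{hodge-thm}\,(3), it extends to an irreducible space $C$ finite over $Y\times\overline T$, where $\overline T$ is a smooth projective compactification. Then $C\to Y$ is proper and surjective.

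Along $C^\circ$ the embedding is flat. So it stays injective and equivariant, and it preserves the pairings up to the same constant. It therefore identifies the pullbacks of $L_0$ and of the eigenline $L_T$, with proportional metrics. Apply Theorem \ref{hodge-thm}\,(2) to the family over the Zariski closure of the image of $C^\circ$ in $T$. We see that the pullback of $L_0$ is free on $C$. By Lemma \ref{descent-lem}, $L_0$ is free on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
We shrink $S$ around $s$ freely. By Stein factorization, we may assume that $X$ and $S$ are irreducible, $S$ is Stein, and $\pi$ has connected fibers. It suffices to treat a Veronese subalgebra (cf. \cite[Section 2]{fujino-analytic}). We may assume that $m(K_X+\Delta)$ is Cartier and has a nonzero section $\theta$ for some even $m$.

Let $V\to X$ be a projective log resolution on which the relative Iitaka fibration is a morphism $f\colon V\to Y$. Here $Y$ is smooth and projective over $S$, and $f$ has connected fibers. Let $\Delta_V$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Let $m\Gamma$ be the zero divisor of $\theta$ as a section of $m(K_V+\Delta_V)$. We may assume that $\Delta_V+\Gamma$ has simple normal crossing support. On a very general fiber of $f$, the divisor $\Gamma$ has Iitaka dimension zero.

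Choose a nonzero meromorphic top form $\xi$ on $Y$. Put $K_Y=\dv\xi$ and $u=\theta/f^*\xi^m$. On a general fiber, $-\frac1m\dv(u)$ is the restriction of $\Delta_V-\Gamma$. So very general fibers are rigid. The fiber $V_s$ is projective over $X_s$, hence K\"ahler. After a further resolution, Theorem \ref{free-thm} applies with $K=Y_s$. It gives $k>0$ and holomorphic functions $g_j$ on $Y^\circ$ such that the sections $g_ju^k$ satisfy \eqref{free-eq}.

For a prime divisor $P$ on $Y$, let $d_P$ be the largest number such that $\Gamma-d_Pf^*P\geq0$ over the general point of $P$. Put
$$
D=\sum_P d_PP,\qquad B_V=\Delta_V-\Gamma+f^*D.
$$
Let $b_P$ be the log canonical threshold of $f^*P$ for $(V,B_V)$ over the general point of $P$. There $B_V\leq\Delta_V$, with equality along some divisor dominating $P$. Hence $0\leq b_P\leq1$. Put
$$
B_Y=\sum_P(1-b_P)P,\qquad M_Y=D-K_Y-B_Y.
$$

Consider an arc transversal to $P$ at a general point. The number $c$ of Lemma \ref{conn-lem} for this arc is $b_P+d_P-\ord_P\xi-1$. This is the coefficient $c_P$ of $P$ in $M_Y$. So $\log\|u\|=mc_P\log|t|+o(\log|t|)$. By \eqref{free-eq} and Laurent expansion, the $g_j$ are meromorphic on $Y$, and
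\begin{equation}\label{order-eq}
\min_j\ord_Pg_j=-kmc_P
\end{equation}
for every $P$. The same argument applies after any modification of $V$ and $Y$ which is an isomorphism over a Zariski open subset of $Y$.

Using flattening and resolution, we choose such a modification with three properties. The map $[g_j]$ from $Y$ to projective space is a morphism. The divisor $B_Y$ has simple normal crossing support. Every prime divisor on $V$ whose image in $Y$ has codimension at least two is exceptional over $X$.

By the first property and \eqref{order-eq}, the $g_j$ generate $\OO_Y(kmM_Y)$. Let $H$ be the divisor of a general linear combination of these sections, and put $\Delta_Y=B_Y+\frac1{km}H$. By Bertini's theorem, $(Y,\Delta_Y)$ is log canonical. Moreover $K_Y+\Delta_Y\sim_\Q D\geq0$.

Over an open subset of $S$, every section of $lm(K_V+\Delta_V)$ has the form $f^*g\cdot\theta^l$ with $g$ meromorphic on $Y$. Such an expression is a section of $lm(K_X+\Delta)$ if and only if $\dv(g)+lmD\geq0$. The necessity is clear. The sufficiency follows from the third property, since any remaining poles are exceptional over $X$. So $R(X/S,\Delta)$ and $R(Y/S,\Delta_Y)$ have isomorphic Veronese subalgebras. We conclude by Theorem \ref{mmp-thm}\,(1).
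\end{proof}

We finish by showing that class $\mathcal C$ is not enough. Twisting by an automorphism of infinite order is a classical source of non-K\"ahler examples; see \cite{magnusson}.

\begin{ex}\label{counter}
The polynomial $x^4+x+1$ has Galois group $S_4$ and non-real roots $a_1,\bar a_1,a_2,\bar a_2$. The product $\lambda=a_1a_2$ is not a root of unity. Otherwise its Galois conjugates $|a_1|^2$ and $|a_2|^2$ would equal one, and $a_1$ would be a root of unity by Kronecker's theorem. Let $A=\C^2/\mathbb Z[(a_1,a_2)]$. Multiplication by $(a_1,a_2)$ is an automorphism of the torus $A$, and it acts on $H^0(A,K_A)$ by $\lambda$.

Let $(S,s)$ be a cusp singularity whose minimal resolution $Y$ has a cycle $C$ of three smooth rational curves as exceptional divisor. For a suitable Stein representative, $K_Y+C\sim0$ and $\pi_1(Y)=\mathbb Z$. Let $f\colon X\to Y$ be the flat $A$-bundle whose monodromy is the above automorphism. Put $\Delta=f^*C$. Then $(X,\Delta)$ is a log smooth fourfold. The fibers over $S\setminus\{s\}$ are isomorphic to $A$, and the components of $X_s$ are isomorphic to $\mathbb P^1\times A$.

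We have $K_X+\Delta=f^*\mathcal M$ for a flat line bundle $\mathcal M$ with holonomy $\lambda^{\pm1}$. Its restriction to $C$ is not torsion. So every section of $\mathcal M^k$ near $C$, with $k>0$, vanishes along $C$. If $R(X/S,\Delta)_s$ were generated in degrees at most $d$, all sections of $\mathcal M^k$ would vanish along $C$ to order at least $k/d$. But $\mathcal M$ is numerically trivial over $S$. By Kodaira vanishing and Castelnuovo--Mumford regularity, there is one effective divisor $E$ supported on $C$ such that $\mathcal M^k(-E)$ is generated over $S$ for all $k$. Hence $R(X/S,\Delta)$ is not finitely generated at $s$.
\end{ex}

\end{document}
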